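\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propA}{Proposition}
\renewcommand{\thepropA}{\Alph{propA}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\OC}{\mathcal{OC}}
\newcommand{\Bun}{\mathcal{B}^{\mathrm{un}}}
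\newcommand{\Bord}{\mathrm{Bord}^{\mathrm{nc}}_{012}}
\newcommand{\Disk}{\mathrm{Disk}}
\newcommand{\Cat}{\mathrm{Cat}_\infty}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Nat}{\mathrm{Nat}}
\newcommand{\Env}{\mathrm{Env}}
\newcommand{\Fib}{\mathrm{Fib}}
\newcommand{\PSh}{\mathrm{PSh}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\re}{\operatorname{Re}}
\DeclareMathOperator*{\colim}{colim}

\title[Proper objects define non-compact $2$D field theories]{Proper objects define non-compact $2$D field theories, with or without a Calabi--Yau structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

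\begin{abstract}
We prove Lurie's non-compact cobordism hypothesis: extended oriented $2$-dimensional field theories with positive boundary, valued in any symmetric monoidal $(\infty,2)$-category, are classified by Calabi--Yau objects.
We also determine what survives when the Calabi--Yau structure is dropped.
For an object that is only proper, or only smooth, the spaces of natural operations on the traces of powers of the Serre functor are finite complexes built from arcs on surfaces.
They receive maps from strata of meromorphic differentials in every genus, and agree with these strata in genus zero.
Along the way we give a short proof of the classification of open field theories announced by Barkan and Steinebrunner.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(\cC,\otimes,\one)$ be a symmetric monoidal $(\infty,2)$-category, and let $\Omega\cC$ be the $\infty$-category of endomorphisms of $\one$.
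An endomorphism $f$ of a dualizable object $X$ has a trace $\tr(f)\in\Omega\cC$, and $\SO(2)$ acts on $\tr(\id_X)=\ev\circ\coev$.
When $X$ is a linear category, this is its Hochschild homology with the usual circle action.
The cobordism hypothesis attaches a $2$-dimensional field theory to such a category only if it is both smooth and proper.
Many categories of interest have just one of these two properties, and we determine which field theory they define.

Call a dualizable object $X$ \emph{proper} if $\ev$ has a right adjoint.
This adjoint has the form $(S\otimes\id)\circ\coev$ for a unique endomorphism $S$ of $X$, the \emph{Serre endomorphism}, which need not be invertible.
A \emph{Calabi--Yau object} is a dualizable object with an $\SO(2)$-invariant $2$-morphism $\eta\colon\ev\circ\coev\to\id_\one$ that is the counit of an adjunction $\ev\dashv\coev$.
It is proper, and $\eta$ trivializes $S$.

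Let $\Bord$ be the symmetric monoidal $(\infty,2)$-category of oriented $0$-manifolds, $1$-bordisms, and those $2$-bordisms in which every component meets the source.

\begin{thm}[Non-compact cobordism hypothesis]\label{thm:main}
For every symmetric monoidal $(\infty,2)$-category $\cC$, evaluation at the point and at the disk $S^1\to\emptyset$ is an equivalence
\[
\Map^\otimes(\Bord,\cC)\xrightarrow{\ \simeq\ }\{\text{Calabi--Yau objects of }\cC\}.
\]
\end{thm}

\begin{rem}
Lurie stated this theorem, with an outline of a strategy, in \cite[Theorem 4.2.11]{Lur09}.
Barkan--Steinebrunner--Zhang supplied one of the ingredients, which we use, and they record the statement as not yet proved \cite[\S8.3]{BSZ25}.
It is not the cobordism hypothesis for any tangential structure, because a Calabi--Yau object is usually not fully dualizable.
No colimits are required in $\cC$.
\end{rem}

Our method also applies when there is no Calabi--Yau structure. In that case we know of no earlier prediction of the answer.
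For tuples $\bk=(k_1,\dots,k_n)$ and $\bl=(l_1,\dots,l_m)$ of non-negative integers, let $\Nat(\bk;\bl)$ be the space of operations
\[
\tr(S^{k_1})\otimes\dots\otimes\tr(S^{k_n})\longrightarrow\tr(S^{l_1})\otimes\dots\otimes\tr(S^{l_m})
\]
that are natural in the pair $(\cC,X)$ with $X$ proper.
By Theorem~\ref{thm:main}, restriction to Calabi--Yau objects gives a map $\Nat(\bk;\bl)\to\coprod_W B\Diff_\partial(W)$, where $W$ runs over the positive-boundary bordisms from $n$ circles to $m$ circles.
Write $\Nat_W(\bk;\bl)$ for the part that lies over $B\Diff_\partial(W)$.

If all $k_i,l_j\geq1$, let $\cH_g(\bk;\bl)$ be the moduli space of closed Riemann surfaces of genus $g$ with distinct points $p_i,z_j$ and a meromorphic $1$-form with divisor
\[
\textstyle\sum_j(l_j-1)z_j-\sum_i(k_i+1)p_i .
\]
We include in the data one of the $k_i$, respectively $l_j$, positive horizontal directions at each marked point.
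Real oriented blow-up at the marked points turns such a surface into a bordism.

\begin{thm}[Operations for proper objects]\label{thm:proper}
\leavevmode
\begin{enumerate}[(1)]
\item $\Nat_W(\bk;\bl)$ is the homotopy quotient of the arc complex $|\cA(W)|$ of Definition~\ref{def:arcs} by the mapping class group of $W$.
It is empty unless $\chi(W)=\sum k_i-\sum l_j$, and $\Nat(\bk;\bl)$ has the homotopy type of a finite complex.
\item Suppose that $W$ is connected of genus $g$, that $n,m\geq1$, and that all $k_i,l_j\geq1$.
Then the blow-up map $\cH_g(\bk;\bl)\to B\Diff_\partial(W)$ lifts canonically to a map $\cH_g(\bk;\bl)\to\Nat_W(\bk;\bl)$.
\item For $g=0$ this lift is an equivalence.
\end{enumerate}
\end{thm}

Thus strata of differentials act on the twisted Hochschild homology of every proper object, as moduli spaces of curves do for Calabi--Yau objects.
We do not claim that the lift is an equivalence for $g>0$; see Remark~\ref{rem:genus}.

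\begin{example}
Let $R$ be an $\mathrm{E}_\infty$-ring, and let $\cC$ be the $(\infty,2)$-category of presentable stable $R$-linear categories.
\begin{enumerate}[(a)]
\item If $A$ is an $R$-algebra, or a small $R$-linear category, with perfect mapping modules, then $\mathrm{Mod}_A$ is proper and $S$ is given by the bimodule $A^\vee$.
The circle action on $\tr(\id)=\mathrm{HH}(A)$ is the usual one \cite{HSS17}.
So a non-degenerate trace $\mathrm{HH}(A)_{h\SO(2)}\to R$ is the same thing as a non-compact extended field theory with value $\mathrm{Mod}_A$ at the point.
\item If $A$ is smooth, then $\mathrm{Mod}_A$ becomes proper after reversing the $2$-morphisms of $\cC$, and $S$ is the inverse dualizing bimodule $A^!$.
Theorem~\ref{thm:main} now identifies smooth Calabi--Yau structures with field theories on surfaces that have an output in every component.
\item In the setting of (b), $\tr(S^k)=\mathrm{HH}(A,(A^!)^{\otimes_Ak})$ is the complex of non-commutative $k$-vector fields, and $\tr(S)$ is Hochschild cohomology.
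The stratum $\cH_0(1;1,\dots,1)$ is the space of configurations in the plane modulo translation.
These are the spaces of operations in Deligne's conjecture, and Theorem~\ref{thm:proper} extends them to all $k$ and all genera.
\end{enumerate}
\end{example}

\subsubsection*{Open field theories}
Let $\cO$ be the open bordism category, whose objects are disjoint unions of intervals.
An \emph{$\mathrm{E}_1$-Calabi--Yau algebra} in a symmetric monoidal $\infty$-category $\cV$ is an $\mathrm{E}_1$-algebra $A$ with a cocone from its cyclic bar construction $\Lambda^\op\to\cV$ to $\one$, such that the resulting pairing $A\otimes A\to\one$ is non-degenerate.
If $\int_{S^1}A$ exists, then such a cocone is an $\SO(2)$-invariant map $\int_{S^1}A\to\one$.

\begin{thm}\label{thm:open}
Evaluation at the interval identifies $\Map^\otimes(\cO,\cV)$ with the space of $\mathrm{E}_1$-Calabi--Yau algebras in $\cV$.
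\end{thm}

This was announced by Barkan and Steinebrunner, see \cite[\S1]{BSZ25}.
As far as we know their proof has not appeared, so we give an independent one.
In particular, \cite[Theorem 1.1]{BSZ25} holds unconditionally.

\subsubsection*{Related work}
\begin{enumerate}[a.]
\item \emph{Surface operations.}
On chain level, operations on the Hochschild homology of proper Calabi--Yau algebras are due to Costello \cite{Cos07}, Kontsevich--Soibelman \cite{KS09} and Wahl--Westerland \cite{WW16}.
Their universality is due to Wahl \cite{Wah16}.
The smooth case is treated by Kontsevich--Takeda--Vlassopoulos \cite{KTV21,KTV23}, who also use directed ribbon graphs to act on non-commutative polyvector fields.
The framed $\mathrm{E}_2$-structure is constructed by Brav--Rozenblyum \cite{BR23}.
\item \emph{Cobordism hypotheses.}
For fully dualizable objects see \cite{Lur09,SP09,GP21}.
We only use the $1$-dimensional case \cite{Hpz12}.
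\item \emph{Cyclic operads.}
Theorem~\ref{thm:open} is due to Costello for rational chain complexes \cite{Cos07} and to M\"uller--Woike for bicategories \cite{MW24}.
The relation between invariant pairings and traces goes back to Getzler--Kapranov \cite{GK95} and \cite{KS09}.
Surfaces were first obtained from a resolution of the associative cyclic operad in \cite{Cos04}.
The annuli in Proposition~\ref{propA}(2) are a space-level form of the wheeled completion studied by Markl--Merkulov--Shadrin \cite{MMS09}.
\end{enumerate}

\section{The bordism category and its unfolding}

Manifolds are compact and oriented unless we say otherwise, and colimits of spaces are homotopy colimits.
We enlarge the universe when necessary.

\subsection{The open-closed category}
Let $\cB$ be the $1$-dimensional bordism $\infty$-category.
It is the free symmetric monoidal $\infty$-category on a dualizable object \cite{Lur09,Hpz12}.
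Its unoriented version $\Bun$ is free on an object with a non-degenerate $C_2$-invariant pairing (Lemma~\ref{lem:unoriented}).

We use the $\infty$-category $\OC$ of \cite{BSZ25}.
Its objects are $1$-manifolds.
A morphism $W\colon N\to N'$ is a surface with corners whose boundary consists of $N$, $N'$ and a free boundary, and each component of $W$ must meet $N$ or the free boundary.
The full subcategory on disjoint unions of intervals is $\cO$.
Thus $\cO(I,\emptyset)=\coprod_WB\Diff(W\text{ rel }I)$, where $W$ runs over surfaces without closed components with marked boundary intervals $I$.

Let $\Disk$ be the $\infty$-category of disjoint unions of intervals and embeddings, which is free on an $\mathrm{E}_1$-algebra.
Embeddings of $1$-manifolds define morphisms of $\OC$.
This identifies $\Disk$ with the subcategory of $\cO$ whose morphisms are unions of disks with one outgoing interval each.
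We need three results from \cite{BSZ25}.

\begin{enumerate}[({B}1)]
\item \cite[\S4.1]{BSZ25} The fibre of $\OC(D,N)\to\OC(\emptyset,N)$ at $W$ is the space of embeddings of $D$ in the free boundary of $W$, naturally in $D\in\Disk$.
\item \cite[Proposition B]{BSZ25} For $w\in\cO$ and $N\in\OC$, the map $\colim_{D\in\Disk_{/N}}\cO(w,D)\to\OC(w,N)$ is an equivalence.
\item \cite[\S5, \S6]{BSZ25} Let $N$ be closed, let $D\in\Disk_{/N}$ meet all its components, and let $w\in\cO$.
The fibre of $\cO(w,D)\to\OC(w,N)$ at $W$ is discrete.
It is the set of isotopy classes of families of disjoint arcs in $W$, one from each component of $N\setminus D$ to the free boundary.
The corresponding morphism $w\to D$ is $W$ cut along the arcs.
Merging two adjacent intervals of $D$ deletes an arc, and inserting an interval doubles one.
Moreover, the non-empty objects of $\Disk_{/S^1}$ form the paracyclic category, which is weakly contractible.
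\end{enumerate}
In \cite{BSZ25} the description in (B3) is given for one circle.
The general case follows by cutting at one circle after another.

\subsection{Unfolding}
By a \emph{fibration} we mean a symmetric monoidal functor $\cE\to\cB$ that is a cocartesian fibration and whose cocartesian edges are closed under $\otimes$.
Equivalently, it is a lax symmetric monoidal functor $P\mapsto\cE_P$ from $\cB$ to $\Cat$.
Maps of fibrations are symmetric monoidal and preserve cocartesian edges.

A symmetric monoidal functor $Z\colon\cB\to\cC$ to an $(\infty,2)$-category gives a fibration $\cE(\cC)$ with fibres $\cC(\one,ZP)$.
Its objects are pairs $(P,f\colon\one\to ZP)$.
A morphism $(P,f)\to(P',f')$ is a bordism $\kappa\colon P\to P'$ with a $2$-morphism $Z(\kappa)f\to f'$.

\begin{thm}[Unfolding]\label{thm:unfold}
Every fibration has the form $\cE(\cD)$ for an essentially surjective symmetric monoidal functor $\cB\to\cD$.
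For such a $\cD$ and any $\cC$, symmetric monoidal functors $\cD\to\cC$ under $\cB$ are equivalent to maps of fibrations $\cE(\cD)\to\cE(\cC)$.
\end{thm}

\begin{proof}[Note on the theorem]
Unfolding was proposed in \cite[\S3.3]{Lur09} and is established by Haugseng--Nikolaus \cite{HN26}.
The form above is an instance of monadicity.
Let $\cP(-)$ denote $\Cat$-enriched presheaves with Day convolution.
Restriction $\cP(\cD)\to\cP(\cB)$ is conservative and preserves colimits, and it satisfies the projection formula because all objects of $\cB$ are dualizable.
Hence $\cP(\cD)$ is the category of modules over the commutative algebra $R=\cD(-,\one)$ in $\cP(\cB)$.
Colimit-preserving symmetric monoidal functors $\mathrm{Mod}_R\to\cP(\cC)$ under $\cP(\cB)$ are algebra maps $R\to\cC(Z-,\one)$, and they send $\cD$ to $\cC$.
Conversely, any $R$ gives a $\cD$, namely the free modules on the objects of $\cB$.
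Finally, duality $\cB\simeq\cB^\op$ identifies commutative algebras in $\cP(\cB)$ with fibrations.
\end{proof}

The functor $\partial\colon\OC\to\cB$ that takes $N$ to $\partial N$ and a surface to its free boundary is a fibration.
The pushforward of $N$ along $\kappa$ is $N\cup\kappa$.
The fibre $\OC_P$ consists of $1$-manifolds with boundary $P$ and of bordisms relative to $P$ in which each component meets the source.
In other words, $\OC=\cE(\Bord)$, as observed in \cite[\S8.3]{BSZ25}.
We take this as our model of $\Bord$.

\section{Preliminaries and outline of the proof}

\subsection{Three ways to compute mapping spaces}

\begin{lem}\label{lem:sifted}
Let $\cK_\bullet$ be a simplicial object in $\infty$-categories, or in symmetric monoidal $\infty$-categories, with compatible essentially surjective functors from a fixed set $O$.
Then $O\to|\cK_\bullet|$ is essentially surjective, and $|\cK_\bullet|(x,y)\simeq|\cK_\bullet(x,y)|$ for $x,y\in O$.
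\end{lem}
\begin{proof}
The $\infty$-category $\cK_q$ is the completion of the Segal space $[r]\mapsto\coprod_{x_0,\dots,x_r\in O}\prod_i\cK_q(x_{i-1},x_i)$.
Realization commutes with finite products, so the levelwise realization is again a Segal space.
Completion preserves colimits and the mapping spaces of Segal spaces.
Sifted colimits of symmetric monoidal $\infty$-categories are computed in $\Cat$.
\end{proof}

\begin{lem}\label{lem:freemor}
Let $\cU\langle K\rangle$ be obtained from a symmetric monoidal $\infty$-category $\cU$ by freely adjoining morphisms $x_c\to\one$ for $c$ in a set $K$.
Then $\cU\to\cU\langle K\rangle$ is essentially surjective and
\[
\cU\langle K\rangle(y,\one)\simeq\coprod_{r\geq0}\Big(\coprod_{c_1,\dots,c_r\in K}\cU(y,x_{c_1}\otimes\dots\otimes x_{c_r})\Big)_{h\Sigma_r}.
\]
\end{lem}
\begin{proof}
The full subcategory on the image of $\cU$ has the same universal property, which gives the first claim.
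Let $R$ be the free commutative algebra on $\coprod_cx_c$ in $\PSh(\cU)$.
Then $\PSh(\cU\langle K\rangle)$ and $\mathrm{Mod}_R(\PSh(\cU))$ have the same universal property among presentably symmetric monoidal $\infty$-categories.
So the left side of the formula is $R(y)$, which is the right side.
\end{proof}

The next lemma is a form of the calculus of fractions, cf.\ \cite[\S7.2]{Cis19}.

\begin{lem}\label{lem:fractions}
Let $\gamma\colon\cK\to\cK[U^{-1}]$ be a localization.
Let $d\colon J\to\cK$ be a diagram such that $J$ is weakly contractible and $\gamma d$ inverts all morphisms.
If the presheaf $Y=\colim_j\cK(-,d(j))$ inverts $U$, then $Y\simeq\cK[U^{-1}](\gamma-,\gamma d(j))$ for every $j\in J$.
\end{lem}
\begin{proof}
Since $Y$ inverts $U$, we have $Y\simeq\gamma^*\gamma_!Y$.
The presheaf $\gamma_!Y$ is a weakly contractible colimit of representables along equivalences.
\end{proof}

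\subsection{Outline of the proof}
Let $\cW$ be the free symmetric monoidal $\infty$-category on an $\mathrm{E}_1$-algebra $A$ whose underlying object is dualizable, and put $M=A^\vee$.
The interval is a self-dual algebra in $\cO$, so we have symmetric monoidal functors
\[
\Disk\longrightarrow\cW\longrightarrow\cO\xrightarrow{\ \partial\ }\cB .
\]
We picture objects of $\cW$ as unions of intervals coloured $A$ or $M$.

\begin{defn}
Let $W$ be a surface in which some boundary intervals are designated as \emph{roots}.
A \emph{flow} on $W$ exists only if each component is a disk with exactly one root or an annulus with no root.
In that case, a flow is a choice of orientation of the core of each annulus.
\end{defn}

\begin{propA}\label{propA}
\leavevmode
\begin{enumerate}[(1)]
\item $\cO$ is the free symmetric monoidal $\infty$-category on an $\mathrm{E}_1$-Calabi--Yau algebra.
\item The fibre of $\cW(w,w')\to\cO(w,w')$ at $W$ is the set of flows on $W$.
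Here the roots are the $M$-intervals of $w$ and the $A$-intervals of $w'$.
\end{enumerate}
\end{propA}

Part (1) is Theorem~\ref{thm:open}.
To prove it we resolve the associative cyclic operad by free ones, for which the statement becomes a computation with graphs.

Passing from $\cO$ to $\Bord$ through fibrations is the strategy suggested in \cite[\S4.2]{Lur09} and \cite[\S8.3]{BSZ25}.
We implement it by a localization, which applies equally well to $\cW$.
Let $u\colon\one\to A$ be the unit of the algebra.
For each of $\cU=\Disk,\cW,\cO$ we will construct the universal fibration $L\cU$ that receives a functor from $\cU$ over $\cB$ making $u$ cocartesian.

\begin{propA}\label{propB}
\leavevmode
\begin{enumerate}[(1)]
\item $L\Disk$ is the initial fibration.
\item The inclusion $\cO\subset\OC$ induces an equivalence $L\cO\simeq\OC$.
\item Every object of $(L\cW)_\emptyset$ is given by a closed $1$-manifold with marked intervals coloured $M$.
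For two such objects, the fibre of $(L\cW)_\emptyset(N',N)\to\OC_\emptyset(N',N)$ at $W$ is $|\cA(W)|$, naturally in $W$.
\end{enumerate}
\end{propA}

By (1), every fibration $\cE(\cC)$ contains a canonical algebra.
In Section~\ref{sec:main} we show that it is dualizable exactly when the object $X$ classified by $\cB\to\cC$ is proper, and that its Calabi--Yau structures are those of $X$.
Section~\ref{sec:strata} compares $\cA(W)$ with strata of differentials.

\section{Proposition A: cyclic operads and spines}

Graphs are finite, may have legs, and have vertices of valence at least $1$.
They are always ribbon graphs, so the set $H_v$ of half-edges at each vertex $v$ is cyclically ordered.
A component may be an edge without vertices, which has two legs, or a circle without vertices.
Legs count as edges.

\subsection{Traces on algebras over cyclic operads}
Let $K=(K(n))_{n\geq1}$ be a sequence of sets.
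A \emph{$K$-decoration} of a graph chooses at each vertex $v$ a half-edge and an element of $K(|H_v|)$.
Let $FK(n)$ be the set of isomorphism classes of $K$-decorated trees with $n\geq1$ legs, one of which is distinguished.
Substitution of trees into vertices makes $F$ a monad.
By a \emph{cyclic operad} we mean an $F$-algebra $P$.
The group $\mathbb{Z}/n$ acts on $P(n)$, so $P(H)$ is defined for every non-empty finite cyclically ordered set $H$.
For a graph $G$ we put $P(G)=\prod_vP(H_v)$.

A cyclic operad has an underlying non-symmetric operad, with $n$-ary operations $P(n+1)$.
Let $\Env(P)$ be its symmetric monoidal envelope.
For a non-empty finite set $I$, let $T_P(I)$ be the set of pairs consisting of a cyclic order on $I$ and an element of $P(I)$.
Grafting makes $T_P$ a presheaf on the non-empty objects of $\Env(P)$.

\begin{defn}
A \emph{trace} on a $P$-algebra $A\colon\Env(P)\to\cV$ is a map of presheaves $\tau\colon T_P\to\cV(A^{\otimes-},\one)$.
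The tree without vertices is a $C_2$-fixed element of $T_P(\{1,2\})$, so it gives a pairing $b\in\cV(A^{\otimes2},\one)^{hC_2}$.
We write $\cU(P)$ for the free symmetric monoidal $\infty$-category on a $P$-algebra with a trace whose pairing is non-degenerate.
\end{defn}

Non-degeneracy is imposed by a pushout along the functor to $\Bun$ from the free symmetric monoidal $\infty$-category on an invariant pairing.
In particular there is a natural functor $\Bun\to\cU(P)$.

For the terminal cyclic operad we have $\Env(*)=\Disk$, and $T_*(I)$ is the set of cyclic orders on $I$.
The category of elements of $T_*$ is $\Lambda^\op$, and its projection to $\Disk$ is the cyclic bar construction.
Thus $\cU(*)$ is free on an $\mathrm{E}_1$-Calabi--Yau algebra.

The disks with incoming boundary $I\neq\emptyset$ form contractible components of $\cO(I,\emptyset)$, one for each cyclic order on $I$.
So $T_*$ is a subpresheaf of $\cO(-,\emptyset)$, which defines a trace on the interval.
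Its pairing is the strip, which is non-degenerate.
We obtain a functor $\cU(*)\to\cO$, and we must show that it is an equivalence.
Its restriction to $\Bun$ is the functor that thickens a $1$-manifold to the disk bundle of its tangent bundle, because both classify the strip.

\begin{lem}\label{lem:resolution}
Let $P_\bullet\to P$ be an augmented simplicial cyclic operad with $|P_\bullet(n)|\simeq P(n)$ for all $n$.
Then $|\cU(P_\bullet)|\simeq\cU(P)$.
\end{lem}
\begin{proof}
In each degree, the nerves of $\Env(P)$ and of the category of elements $\int T_P$ are coproducts of finite products of the sets $P(n)$.
Hence $|\Env(P_\bullet)|\simeq\Env(P)$ and $|\int T_{P_\bullet}|\simeq\int T_P$.
The space of algebras with a trace is
\[
\textstyle\Map^\otimes(\Env(P),\cV)\times_{\Map(\int T_P,\cV)}\Map(\int T_P,\cV_{/\one}),
\]
so it is the totalization of the corresponding spaces for $P_\bullet$.
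All the maps involved preserve the pairing.
\end{proof}

\begin{lem}\label{lem:free}
We have $\cU(FK)\simeq\Bun\langle K\rangle$, where $c\in K(n)$ is adjoined as a morphism $A^{\otimes n}\to\one$.
\end{lem}
\begin{proof}
The underlying operad of $FK$ is free on operations $m_{c,f}$ of arity $n-1$, where $c\in K(n)$ and $f\in\mathbb{Z}/n$ selects the output.
Free $\infty$-operads are also given by trees \cite{GHK22}.
So an $FK$-algebra in $\cV$ is an object $A$ with morphisms $m_{c,f}\colon A^{\otimes n-1}\to A$.

Let $h_n$ be the presheaf on the non-empty objects of $\Env(FK)$ represented by a set with $n$ elements.
Consider the square
\begin{equation}\label{eq:square}
\begin{array}{ccc}
\coprod_{n,\,c\in K(n),\,f\in\mathbb{Z}/n}h_n&\longrightarrow&\coprod_{n,\,c\in K(n)}h_n\\[2pt]
\downarrow&&\downarrow\\[2pt]
(h_2)_{hC_2}&\longrightarrow&T_{FK}.
\end{array}
\end{equation}
Here $T_{FK}(I)$ is the set of decorated trees with legs $I$.
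These have no automorphisms, as $I\neq\emptyset$.
The top left, top right and bottom left terms are the sets of such trees with a marked half-edge, vertex and edge, respectively.
Over a given tree, the homotopy pushout of these three sets is the incidence graph of its vertices and edges.
This graph is contractible, so \eqref{eq:square} is a pushout of presheaves of spaces.

A trace therefore consists of an invariant pairing $b$, morphisms $c\colon A^{\otimes n}\to\one$, and for each $(c,f)$ a path from $c$ to $b\circ(m_{c,f}\otimes\id)$, with the inputs rotated according to $f$.
If $b$ is non-degenerate, then $m\mapsto b\circ(m\otimes\id)$ is an equivalence $\cV(A^{\otimes n-1},A)\simeq\cV(A^{\otimes n},\one)$.
So the space of choices of $m_{c,f}$ together with its path is contractible, and only $A$, $b$ and the $c$ remain.
\end{proof}

By Lemma~\ref{lem:freemor}, $\cU(FK)(I,\emptyset)$ is the moduli space of $K$-decorated graphs with legs $I$, where a circle without vertices contributes $B\mathrm{O}(2)$.
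The universal trace sends a decorated tree to itself.
The functor $\cU(FK)\to\cU(*)\to\cO$ sends a graph to its thickening.

\subsection{The category of spines}
Let $W\in\cO(I,\emptyset)$ be connected.
Call $W$ \emph{exceptional} if $I=\emptyset$ and $W$ is a disk or an annulus.
Suppose that $W$ is not exceptional.
Then the components of $\Diff(W\text{ rel }I)$ are contractible \cite{Gra73}.

A \emph{spine} of $W$ is a graph with legs $I$, together with an isotopy class of identifications of its thickening with $W$.
Spines have no automorphisms.
This is clear if there is a leg.
Otherwise $\chi(W)<0$, and then no non-trivial periodic diffeomorphism is isotopic to the identity.
Let $\cG_W$ be the category of spines, where a morphism $G'\to G$ exhibits $G'$ as the result of substituting a tree into each vertex of $G$.
Every cyclic operad $P$ defines a functor $G\mapsto P(G)$ on $\cG_W$.

\begin{lem}\label{lem:spines}
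The category $\cG_W$ is weakly contractible.
\end{lem}
\begin{proof}
If $W$ is a disk, the spine with one vertex is terminal.
Otherwise we use the classical theorem that the poset $\cG^{\geq3}_W$ of spines with all valences at least $3$ is contractible \cite{Har86,Pen04}.

Let $\cG_W^{\geq2}$ be the full subcategory of spines without univalent vertices.
Call an edge \emph{dangling} if it cuts off a tree that contains no leg.
Contracting all dangling edges is left adjoint to the inclusion $\cG_W^{\geq2}\subset\cG_W$, because every morphism to an object of $\cG_W^{\geq2}$ contracts them.

An object of $\cG_W^{\geq2}$ is an object of $\cG_W^{\geq3}$ in which each edge is subdivided into a non-empty linearly ordered set of segments.
A morphism $G'\to G$ is a contraction in $\cG_W^{\geq3}$ together with a monotone map, for each surviving edge, from its segments in $G$ to its segments in $G'$.
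On a leg this map must preserve the outermost segment.
So $\cG_W^{\geq2}\to\cG_W^{\geq3}$ is a cocartesian fibration.
Its fibres are products of copies of $\Delta^\op$ and of categories with a zero object, so they are weakly contractible.
\end{proof}

\subsection{Proof of Proposition~\ref{propA}}

\begin{proof}[Proof of (1)]
Let $P_q=F^{q+1}(*)$ be the standard resolution of the terminal cyclic operad.
The simplicial sets $P_\bullet(n)$ are contractible, as they have extra degeneracies.
For $W\in\cO(I,\emptyset)$ let $\Fib_W(P)$ be the fibre of $\cU(P)(I,\emptyset)\to\cO(I,\emptyset)$.
By Lemmas~\ref{lem:sifted}, \ref{lem:resolution} and~\ref{lem:free}, the objects of $\cU(*)$ are the powers of the self-dual object $A$, and
\[
\Fib_W(*)\simeq|\Fib_W(P_\bullet)|.
\]
It suffices to show that this space is contractible.
If $W$ has components $W_a$, the natural map $\prod_a\Fib_{W_a}(P)\to\Fib_W(P)$ is an equivalence for free $P$.
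So we may assume that $W$ is connected.

\emph{Non-exceptional surfaces.}
Here $\Fib_W(FK)$ is the set of $K$-decorated spines of $W$.
For any $P$ and any spine $G$, we may apply the trace at each vertex and contract along the edges.
This gives a map $P(G)\to\pi_0\Fib_W(P)$ that is natural in $P$.
For $P=FK$, an element of $P(G)$ is a morphism $G'\to G$ with a decoration of $G'$, and its image is the decorated spine $G'$.
The category of elements of $G\mapsto FK(G)$ is thus the disjoint union of the categories $(\cG_W)_{G'/}$ over all decorated spines $G'$.
Each of them has an initial object, so
\[
\colim_{G\in\cG_W}P(G)\simeq\Fib_W(P)\qquad\text{for free }P.
\]
Both sides are discrete, so this equivalence is natural for all maps between free cyclic operads.
Hence $\Fib_W(*)\simeq\colim_G|P_\bullet(G)|\simeq|\cG_W|$, which is contractible by Lemma~\ref{lem:spines}.

\emph{The exceptional annulus.}
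Let $P^{(2)}\subset P$ be the cyclic suboperad of elements with two legs.
If $P$ is free, then $P^{(2)}$ is free as a monoid on the trees that have exactly one vertex on the path between their legs.
Reversal acts freely on these generators, because that vertex has a distinguished half-edge.
So $P^{(2)}$ is a free cyclic operad.
A graph without legs that thickens to an annulus is a circle or a necklace of such generators.
Therefore $\Fib_W(P^{(2)})\to\Fib_W(P)$ is an equivalence for free $P$.
Now $P_\bullet^{(2)}$ resolves the initial cyclic operad, whose $\cU$ is $\Bun$.
So $\Fib_W(*)$ is the fibre of the thickening map $B\mathrm{O}(2)\to B\Diff(W)$, which is an equivalence.

\emph{The exceptional disk.}
Extend $T_P$ to $\emptyset$ by left Kan extension.
The trace gives a natural map from $T_P(\emptyset)$ to the part of $\cU(P)(\emptyset,\emptyset)$ over the disk.
For $P=FK$, the square \eqref{eq:square} remains a pushout at $\emptyset$.
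Its first three terms are now the groupoids of decorated trees without legs that have a marked half-edge, vertex or edge.
The map from their pushout to the groupoid of decorated trees without legs again has incidence graphs as fibres, so it is an equivalence.
The bar construction computing $T_P(\emptyset)$ commutes with realization in $P$.
So $\Fib_W(*)$ is the fibre of
\begin{equation}\label{eq:disk}
T_*(\emptyset)=|\Lambda^\op|\longrightarrow B\Diff(D^2).
\end{equation}
By (B1), this fibre is the classifying space of the category of non-empty objects of $\Disk_{/S^1}$.
It is contractible by (B3).
\end{proof}

\begin{proof}[Proof of (2)]
By duality we may assume that $w'=\emptyset$.
For a non-symmetric operad $Q$ in sets, let $\cW(Q)$ be free on a dualizable $Q$-algebra.
As in Lemma~\ref{lem:resolution}, $\cW\simeq|\cW(Q_\bullet)|$, where $Q_\bullet$ is the standard free resolution of the terminal non-symmetric operad.

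If $Q$ is free on $K$, then $\cW(Q)=\cB\langle K\rangle$.
By Lemma~\ref{lem:freemor}, its morphisms $w\to\emptyset$ are directed graphs in which each vertex has a label from $K$ and exactly one outgoing half-edge.
The outgoing legs correspond to the roots.
The Euler characteristic of such a graph is the number of its outgoing legs.
So each component is a tree directed towards its only root, or it has no root and is directed towards a single oriented cycle.

Thus each graph determines a flow on its thickening, and this flow is unchanged by substitution.
Fix a flow on a connected $W$.
If $W$ is not exceptional, each spine has exactly one system of directions that induces this flow.
As in (1), the corresponding part of the fibre is then $\colim_{G\in\cG_W}|Q_\bullet(G)|\simeq*$.
For the exceptional annulus we replace $Q_\bullet$ by its unary part, which is free in each degree and resolves the initial operad.
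This gives the fibre of $B\SO(2)\to B\mathrm{O}(2)$, which consists of the two flows.
\end{proof}

\section{Proposition B: inverting the unit}

\subsection{The universal fibration}
Let $\cU$ be one of $\Disk$, $\cW$ or $\cO$.
For $P\in\cB$ put $\cU_{/P}=\cU\times_\cB\cB_{/P}$.
Its objects are pairs $(w,\kappa\colon\partial w\to P)$.
Let $U$ be the class of morphisms of $\cU_{/P}$ that lie over a morphism of the form $w\otimes u\colon w\to w\otimes A$.
Define
\[
(L\cU)_P=\cU_{/P}[U^{-1}].
\]
Geometrically, $(w,\kappa)$ is the $1$-manifold $w\cup\kappa$ with some marked intervals, and a morphism in $U$ marks one more interval in $\kappa$ with the colour $A$.

\begin{lem}\label{lem:universal}
The $(L\cU)_P$ form a fibration.
Maps of fibrations $L\cU\to\cE$ are equivalent to symmetric monoidal functors $\cU\to\cE$ over $\cB$ that send $u$ to a cocartesian edge.
\end{lem}
\begin{proof}
The $\cU_{/P}$ are the fibres of the free cocartesian fibration on $\cU\to\cB$ \cite{GHN17}.
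The free cocartesian fibration preserves products of functors, so its universal property passes to commutative monoids.
Thus a symmetric monoidal functor $f\colon\cU\to\cE$ over $\cB$ is the same as a map of fibrations, given on fibres by $(w,\kappa)\mapsto\kappa_!f(w)$.

If $f(u)$ is cocartesian, then so are all $f(w\otimes u)$, and this map inverts $U$.
The converse follows by considering $u$ itself in $\cU_{/\partial A}$.
The class $U$ is stable under pushforward and under tensoring with objects, and localization preserves finite products.
So the fibrewise localization is a fibration with the stated property.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propB}(1) and (2)]
The object $\emptyset\in\Disk$ is initial, and each $\emptyset\to D$ is a composite of morphisms $w\otimes u$.
So localization at $U$ inverts all morphisms of $\Disk\times_\cB\cB_{/P}$.
The result is $\colim_{D\in\Disk^\op}\cB(\partial D,P)=\cB(\emptyset,P)$.
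This functor of $P$ is the unit for Day convolution, which proves (1).

In $\OC$ the edge $u$ is cocartesian.
We therefore get a map $L\cO\to\OC$ that sends $(w,\kappa)$ to $w\cup\kappa$.
It is essentially surjective, and every object of $(L\cO)_P$ is equivalent to one of the form $(\emptyset,N)$.
Fix $N$, and consider the diagram $d\colon\Disk_{/N}\to\cO_{/P}$.
Its source has an initial object, with image $(\emptyset,N)$, and all its morphisms become invertible in the localization.
Taking fibres over $\kappa\in\cB(\partial w,P)$ in (B2) gives
\[
\colim_{D\in\Disk_{/N}}\cO_{/P}\big((w,\kappa),d(D)\big)\simeq\OC(w,N)_\kappa\simeq\OC_P(w\cup\kappa,N).
\]
This presheaf inverts $U$.
By Lemma~\ref{lem:fractions}, $(L\cO)_P\to\OC_P$ is fully faithful.
\end{proof}

\subsection{Arc complexes}
Let $S^1_k$ be the circle with $k$ disjoint, evenly spaced marked intervals.
For $k\geq1$, its \emph{corners} are the $k$ complementary intervals.
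For $k=0$ there is one corner, a small interval around the base point.
Put $N'=\bigsqcup_iS^1_{k_i}$ and $N=\bigsqcup_jS^1_{l_j}$, and let $W\in\OC_\emptyset(N',N)$.

\begin{defn}\label{def:arcs}
A \emph{system} in $W$ is a finite family of disjoint embedded arcs from the corners of $N$ to the unmarked part of $N'$, with at least one arc at each corner.
The components of $W$ cut along the arcs are the \emph{pieces}.
Their roots are the marked intervals of $N'$, and those segments of $N$ between consecutive arcs that contain no marked interval.

The multisimplicial set $\cA(W)$ has one simplicial direction for each corner $c$ of $N$.
An $(n_c)$-simplex is an isotopy class of systems with $n_c+1$ arcs at $c$, together with a flow on the pieces.
Faces delete an arc and degeneracies double one.
\end{defn}

Deleting an arc glues a disk, along a side next to its root, to a piece.
If the disk is glued to itself, the core of the new annulus is oriented so that it runs through the disk towards the former root.

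We colour the marked intervals $M$ and so regard $N'$ and $N$ as objects of $\cW_{/\emptyset}$.
A general object $(w,\kappa)$ of $\cW_{/\emptyset}$ is obtained from some $N'$ by marking further intervals with the colour $A$.
Define $\cA(W,w)$ as above, but with arcs and isotopies that avoid these intervals as well.

\begin{lem}\label{lem:local}
For an additional $A$-interval $J\subset\kappa$, the map $|\cA(W,w\sqcup J)|\to|\cA(W,w)|$ is an equivalence.
\end{lem}
\begin{proof}
We first describe the lifts of a simplex.
As $u$ is cocartesian in $\OC$, the fibre of $\OC(w\sqcup J,-)\to\OC(w,-)$ at a bordism is the space of intervals in its free boundary.
Apply this to $W$ and to the cut surface.
By (B3), the set of lifts of a system is the homotopy fibre at $J$ of the inclusion $\kappa\setminus\{\text{endpoints of arcs}\}\to\kappa$.
Let $\kappa_0$ be the component of $\kappa$ that contains $J$.
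A lift is then a gap between the endpoints in the universal cover of $\kappa_0$.
Flows are not affected, because $J$ is not a root.

It suffices to show that the pullback to each simplex $\sigma$ has contractible realization.
A point $t\in\prod_c\Delta^{n_c}$ assigns weights to the arcs of $\sigma$.
Let $\ell(t)$ be the total weight of the arcs that end on $\kappa_0$, which is an affine function of $t$.
A point over $t$ places $J$ either in a gap, or between two parallel copies of an arc whose weights add up to the weight of that arc.
It is determined by the signed weight $s$ between $J$ and a fixed reference gap.

If $\kappa_0$ is an interval, the realization is therefore the convex set $\{(t,s):0\leq s\leq\ell(t)\}$.
If $\kappa_0$ is a circle, it is the increasing union of the convex subcomplexes $\{(t,s):|s|\leq r\ell(t)\}$ for $r\in\mathbb{N}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propB}(3)]
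The claim on objects holds because $A$-intervals can be removed using $U$.

The object $M=A^\vee$ is an $A$-bimodule in $\cW$.
For $S^1_l$ with $l\geq1$, arrange $l$ copies of $M$ in a circle and form the two-sided bar construction at each corner.
For $S^1_0$, form the cyclic bar construction of $A$.
The tensor product over the components of $N$ is a multisimplicial object of $\cW$.
Its image in $\cO$ lies in the subcategory $\Disk$, where it is the same bar construction for the interval as a bimodule over itself.
This image lifts to $\Disk_{/N}$, so we get a diagram
\[
d\colon\textstyle\prod_c\Delta^\op\longrightarrow\cW\times_\cO\cO_{/\emptyset}=\cW_{/\emptyset}.
\]
Its degeneracies lie in $U$, and each face has a degeneracy as a section.
So it becomes a diagram of equivalences in $(L\cW)_\emptyset$, with value $N$.

Let $Y=\colim_n\cW_{/\emptyset}(-,d(n))$.
By (B3) and Proposition~\ref{propA}(2), the fibre at $W$ of
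\[
\cW_{/\emptyset}\big((w,\kappa),d(n)\big)\longrightarrow\cO_{/\emptyset}\big((w,\kappa),d(n)\big)\longrightarrow\OC_\emptyset(w\cup\kappa,N)
\]
is the set of $n$-simplices of $\cA(W,w)$.
Hence the fibre of $Y(w,\kappa)\to\OC_\emptyset(w\cup\kappa,N)$ is $|\cA(W,w)|$.
The base inverts $U$, and so do the fibres by Lemma~\ref{lem:local}.
Thus $Y$ inverts $U$, and Lemma~\ref{lem:fractions} identifies it with $(L\cW)_\emptyset(-,N)$.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}

Fix $Z\colon\cB\to\cC$, classifying a dualizable object $X$, and put $\cE=\cE(\cC)$.
By Lemma~\ref{lem:universal} and Proposition~\ref{propB}(1), the algebra $\partial D^1\in\cB$ has a unique lift to an algebra $A_X\in\cE$ with cocartesian unit.
Its underlying object is $(\partial D^1,\coev)$.

\subsection{Duality in the unfolding}

\begin{lem}\label{lem:duals}
Let $(e,\varepsilon)\colon(P,f)\otimes(P',f')\to\one$ be a pairing in $\cE$, and put $g=Z(e)\circ(\id\otimes f')\colon ZP\to\one$.
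The pairing is non-degenerate if and only if $e$ is non-degenerate and $\varepsilon\colon gf\to\id_\one$ is the counit of an adjunction $g\dashv f$.
\end{lem}
\begin{proof}
A copairing for $(e,\varepsilon)$ lies over a copairing for $e$, so we may assume that $e$ has a copairing $c$.
A morphism $\one\to(P',f')\otimes(P,f)$ over $c$ is a $2$-morphism $Z(c)\to f'\otimes f$.
By duality this is a $2$-morphism $\upsilon\colon\id_{ZP}\to fg$.
The two snake composites lie over identities of $\cB$.
They are given by the triangle composite $f\to fgf\to f$ and by the transpose of $g\to gfg\to g$.
Both conditions in the lemma say that these two composites are invertible for some $\upsilon$.
\end{proof}

Transposition exchanges $\ev$ with $\coev$ and left with right adjoints.
So $A_X$ is dualizable if and only if $X$ is proper.
Its dual is then given by the right adjoint $(S\otimes\id)\circ\coev$ of $\ev$.

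\subsection{Calabi--Yau objects}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Both sides map to the space $\Map^\otimes(\cB,\cC)$ of dualizable objects, and we compare the fibres at $Z$.
By Theorem~\ref{thm:unfold}, the fibre on the left is the space of maps of fibrations $\OC\to\cE$.
By Proposition~\ref{propB}(2), this is the space of symmetric monoidal functors $\cO\to\cE$ over $\cB$ that make $u$ cocartesian.
By Proposition~\ref{propA}(1), it is the space of non-degenerate traces on $A_X$ that lift the trace on $\partial D^1$.

We first describe all lifts of the trace.
Pushing the cyclic bar construction of $A_X$ forward along the given cocone in $\cB$ yields a diagram $\Lambda^\op\to\cE_\emptyset=\Omega\cC$.
A lift is a cocone from this diagram to $\id_\one$.
Since $A_X$ comes from the initial fibration, the diagram factors as
\[
\Lambda^\op\longrightarrow B\Diff(D^2)\xrightarrow{\ \partial\ }B\Diff(S^1)\subset\cB(\emptyset,\emptyset)\xrightarrow{\ Z\ }\Omega\cC .
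\]
The first map induces the equivalence \eqref{eq:disk}, and the second is an equivalence by Smale's theorem.
So a lift is exactly an $\SO(2)$-invariant morphism $\eta\colon Z(S^1)\to\id_\one$.
If the lift comes from a field theory, then $\eta$ is its value on the disk.

The pairing of the lifted trace lies over the free boundary of the strip, which is non-degenerate in $\cB$.
Its $2$-morphism is $\eta\colon\ev\circ\coev\to\id_\one$.
By Lemma~\ref{lem:duals}, the pairing is non-degenerate exactly when $\eta$ is the counit of an adjunction $\ev\dashv\coev$.
\end{proof}

\subsection{Proper objects}

\begin{proof}[Proof of Theorem~\ref{thm:proper}(1)]
Let $\cF$ be the $(\infty,2)$-category with $\cE(\cF)=L\cW$ provided by Theorem~\ref{thm:unfold}.
By Lemma~\ref{lem:universal}, the space of maps $L\cW\to\cE$ is contractible if $A_X$ is dualizable, and it is empty otherwise.
Hence $\cF$ is the free symmetric monoidal $(\infty,2)$-category on a proper object.

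The object $S^1_k\in\Omega\cF$ is obtained by joining $k$ copies of $M=(S\otimes\id)\circ\coev$ in a circle, so it is $\tr(S^k)$.
As $\cF$ is initial, $\Nat(\bk;\bl)=\Omega\cF(N',N)$.
Restriction to Calabi--Yau objects is induced by $L\cW\to L\cO$.
Every component of $W$ has boundary, so $\Diff_\partial(W)$ is equivalent to the mapping class group $\Gamma$.
Proposition~\ref{propB}(3) now gives $\Nat_W(\bk;\bl)\simeq|\cA(W)|_{h\Gamma}$.

Suppose that there is a simplex, with $a$ arcs.
The cut surface has Euler characteristic $\chi(W)+a$.
Since it has a flow, this equals the number of roots, which is $\sum k_i+a-\sum l_j$.
This proves the formula for $\chi(W)$, and it shows that only finitely many $W$ occur.

For each $W$ there are finitely many $\Gamma$-orbits of systems without parallel arcs.
The stabilizer of a simplex is generated by the Dehn twists along the annular pieces and along the incoming circles with $k_i=0$.
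It is therefore free abelian of finite rank.
So $|\cA(W)|_{h\Gamma}$ is built from finitely many products of a cell with a torus.
\end{proof}

\section{Application to strata of differentials}\label{sec:strata}

We now prove parts (2) and (3) of Theorem~\ref{thm:proper}.
Let $W$ be connected, with $n,m\geq1$ and all $k_i,l_j\geq1$.
We may assume that $\chi(W)=\sum k_i-\sum l_j$, since otherwise both spaces are empty.

A point of $\cH_g(\bk;\bl)$ gives a translation surface $(\Sigma,\omega)$, where $\Sigma$ is the complement of the poles.
It has cone angle $2\pi l_j$ at $z_j$, and we call all the $z_j$ zeros.
Parametrize the boundary circles of the blow-up by angle, starting from the chosen directions.
We take the marked intervals to be the sectors of rays with $\re\omega\geq0$ that leave a zero or escape to a pole.
The corners are then the sectors of directions that point to the left.

Let $\cT\to\cH_g(\bk;\bl)$ be the principal $\Gamma$-covering whose points include an isotopy class of identifications of the blow-up with $W$.
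Put $V=H^1(\Sigma,\{z_j\};\mathbb{R})$.
We use two standard facts \cite{Boi15,BCGGM19}.
The period map $\cT\to V\oplus iV$ is a local homeomorphism.
For all but countably many directions, every ray from a zero in that direction escapes to a pole.

\subsection{Leftward systems}
A system is \emph{leftward} for $\omega$ if each arc consists of finitely many straight segments followed by a ray, with $\re\omega<0$ along all of them.
As the arcs are disjoint in $W$, their rays have distinct limits on the boundary circles.
We regard the pieces as subsurfaces of $\Sigma$ cut along the arcs.
A piece then has two kinds of vertices at the zeros.
A \emph{root vertex} lies between two arcs from the same corner.
A \emph{tip} lies between arcs that are separated by a marked interval.

\begin{lem}\label{lem:pieces}
Each piece of a leftward system is a disk with one root or an annulus with none.
The period of $\re\omega$ around an annulus is non-zero, and its integral from a tip of a disk to a root vertex is positive.
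\end{lem}
\begin{proof}
Truncate $\Sigma$ along large convex curves around the poles.
Let $Q$ be a piece with $r$ roots and $t$ tips, and let $x$ be a local primitive of $\re\omega$.
Along $\partial Q$, the function $x$ has a local maximum at each root and at each tip.
In between it has $r+t$ local minima, which lie on the truncating curves.
At the minima and at the roots, the tangent of $\partial Q$ turns positively through a vertical direction.
At the tips it turns negatively through one.
The total turning is $\pi((r+t)+r-t)$, so $\chi(Q)=r$ by Gauss--Bonnet.
This proves the first claim.

From every point of a piece other than a root vertex one can move to the right inside the piece.
Suppose that $Q$ has no root at a pole and that $x$ is single-valued on $Q$.
Then $x$ tends to $-\infty$ at all ends of $Q$, so it has a maximum, and this must be at a root vertex.
The other two claims follow.
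\end{proof}

Orient each core so that the period of $\re\omega$ is positive.
By Lemma~\ref{lem:pieces}, this is compatible with deleting arcs.
So the leftward systems form a multisimplicial subset $\cA(\omega)\subset\cA(W)$.

\begin{lem}\label{lem:surgery}
The space $|\cA(\omega)|$ is contractible.
\end{lem}
\begin{proof}
Take the rays from the zeros in a generic direction pointing to the left, and bend them apart near the poles.
This gives a leftward system $\tau$ with one arc $\tau_c$ at each corner.
We apply Hatcher's surgery flow towards $\tau$, see \cite{Hat91} and \cite[\S2]{HV17}, and check that it stays inside $\cA(\omega)$.

Every leftward system can be put in minimal position with $\tau$ while staying leftward.
Indeed, $\re\omega$ is exact on a bigon, so its two sides run in the same direction.
The same holds for a half-bigon at either end of an arc.
So we can remove an innermost one by rerouting along $\tau$.

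Order the crossings with $\tau$ by listing the $\tau_c$ in a fixed order and traversing each of them from its end at the pole.
Let $\gamma$ be the arc through the first crossing.
Let $\gamma'$ follow $\gamma$ up to this crossing and then follow $\tau_c$ to the pole.
The arc $\gamma'$ is leftward, starts at the same corner as $\gamma$, and has fewer crossings with $\tau$.
It can be made disjoint from the whole system.
The surgery flow transfers the weight of $\gamma$ to $\gamma'$ and repeats.
It preserves the total weight at each corner, so it retracts $|\cA(\omega)|$ onto the subcomplex of systems disjoint from $\tau$.
That subcomplex contracts linearly to $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:proper}(2)]
For a simplex $\sigma$ of $\cA(W)$ let $\cT_\sigma=\{\omega\in\cT:\sigma\in\cA(\omega)\}$.
This set is open, because leftward systems persist under small deformations.
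It is contained in $\cT_{\sigma'}$ for each face or degeneracy $\sigma'$ of $\sigma$.
By Lemma~\ref{lem:surgery}, for each $\omega$ the category of simplices $\sigma$ with $\omega\in\cT_\sigma$ is weakly contractible.
The Seifert--van Kampen theorem \cite[Theorem A.3.1]{HA} therefore shows that the left map in
\begin{equation}\label{eq:zigzag}
\cT\longleftarrow\colim_\sigma\cT_\sigma\longrightarrow\colim_\sigma*=|\cA(W)|
\end{equation}
is an equivalence.
Both maps are $\Gamma$-equivariant.
On homotopy quotients we obtain the map $\cH_g(\bk;\bl)\to\Nat_W(\bk;\bl)$ over $B\Gamma$.
\end{proof}

\subsection{Genus zero}

\begin{proof}[Proof of Theorem~\ref{thm:proper}(3)]
By \eqref{eq:zigzag} it suffices to show that each $\cT_\sigma$ is contractible.
The arcs retract onto the zeros, so $V$ is the direct sum of the first cohomology groups of the pieces relative to their vertices.
Let $C_\sigma\subset V$ consist of the classes that are positive on the oriented cores and on the paths from tips to root vertices.
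This set is non-empty and convex.

We show that the period map embeds $\cT_\sigma$ as an open subset of $V\oplus iV$ whose projection to $V$ has convex fibres and image $C_\sigma$.
Such a projection has a section by a partition of unity, and it is then a homotopy equivalence.
The image is contained in $C_\sigma$ by Lemma~\ref{lem:pieces}.

\emph{Step 1: the vertical foliation is determined by $\sigma$ and $a=[\re\omega]$.}
Let $x$ be a primitive of $\re\omega$ on the universal cover of a piece.
The class $a$ determines its values at the vertices up to a constant, and $x$ tends to $-\infty$ along each side.
Let $h$ be a real number, smaller than the value at the root vertex if there is one.
Flowing to the right retracts $\{x\leq h\}$ onto $\{x=h\}$.
So each component of $\{x\leq h\}$ is bounded by a single leaf.
The leaves at level $h$ therefore correspond to the maximal runs of consecutive left-hand ends that are separated only by tips with $x\leq h$.
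For an annulus there are two infinite runs, one on each side, and they share a leaf.

This describes the measured foliation and the position of the arcs in terms of $(\sigma,a)$.
Conversely, each $a\in C_\sigma$ defines a measured foliation by this rule.
Its pieces are modelled by a plane, a wedge or an infinite cylinder with disjoint leftward slits.

Since $g=0$, the Poincar\'e--Bendixson theorem and the transverse measure show that each leaf is closed or runs into zeros or poles at both ends.
Each leaf meets the arcs finitely often.
Cut along the arcs and along finitely many leaves, including all those at the zeros.
This divides the surface into finitely many \emph{cells}.
They are trapezoids with vertical parallel sides, possibly triangular or unbounded.

\emph{Step 2: convexity.}
Let $\omega_0,\omega_1\in\cT_\sigma$ have the same real periods, and choose a leftward system of class $\sigma$ for each.
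Include among the cuts the leaves through the break points of both systems.
By Step 1, the two marked surfaces are glued in the same pattern from cells of the same widths.
Interpolating the edge vectors and the slopes of the rays linearly gives a path in $\cT_\sigma$ along which the periods vary linearly.
So the fibres of the projection are convex.
If the periods of $\omega_0$ and $\omega_1$ agree, this path is constant, because the period map is a local homeomorphism.
So the period map is injective on $\cT_\sigma$.

\emph{Step 3: every $a\in C_\sigma$ occurs.}
We use a discrete form of Calabi's argument \cite{Cal69}.
Step 1 gives cells with prescribed widths.
We need vertical components for the bounded edges that are positive on the vertical edges and add up to zero around each bounded cell.

Form a directed graph whose vertices are the bounded cells and one vertex $\infty$ that represents all unbounded cells.
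A bounded vertical edge may be crossed from left to right, and any other bounded edge may be crossed in both directions.
What we need is a circulation on this graph that is positive across all vertical edges.
It exists if the graph is strongly connected, since we can then add up directed cycles.

Each cell can be reached from $\infty$, by starting at a left-hand end of its piece.
Suppose that $\infty$ cannot be reached from some cell.
Let $R$ be obtained by gluing all such cells along their common edges.
It is a compact surface whose boundary is vertical, and it lies to the right of its boundary.
As $R$ is planar, its first homology is generated by boundary curves.
So the foliation has a single-valued primitive $x$ on $R$, which must have a maximum.
But from every point of $R$ one can move to the right inside $R$, a contradiction.

Finally, give the rays distinct slopes in the order in which they reach the poles.
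The cells then glue to a translation surface with cone angles $2\pi l_j$ and with ends of total angle $2\pi k_i$.
This is a point of $\cT_\sigma$ with real periods $a$.
\end{proof}

\begin{rem}\label{rem:genus}
In positive genus a region $R$ as in Step 3 can exist, for instance a torus with a hole that is bounded by a closed leaf.
Such a foliation is not the vertical foliation of any meromorphic differential, and the argument breaks down.
For $g>0$ the complete description of the operations is the one by $\cA(W)$.
\end{rem}

\appendix
\section{Unoriented one-dimensional bordisms}

The following case of the cobordism hypothesis \cite{Lur09} is well known.
We deduce it from the oriented case.

\begin{lem}\label{lem:unoriented}
Let $\mathrm{Du}(\cV)$ be the space of non-degenerate pairings $x\otimes y\to\one$ in $\cV$, with $C_2$ exchanging $x$ and $y$.
Then $\Map^\otimes(\Bun,\cV)\simeq\mathrm{Du}(\cV)^{hC_2}$.
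\end{lem}
\begin{proof}
For a $C_2$-set $Y$, let $\cB^Y$ be the $\infty$-category of unoriented $1$-bordisms with an equivariant locally constant map from the orientation double cover to $Y$.
The labelled intervals identify $Y$ with an invariant union of components of $\mathrm{Du}(\cB^Y)$.
This gives a natural map
\[
\Map^\otimes(\cB^Y,\cV)\longrightarrow\Map_{C_2}(Y,\mathrm{Du}(\cV)).
\]
If $Y$ is finite and free, then $\cB^Y$ is a finite coproduct of copies of $\cB$, and the map is an equivalence by the oriented case.

Now put $Y_q=C_2^{q+1}$.
The fibre of the map of nerves $\cB^{Y_q}\to\Bun$ at a chain of bordisms with $r$ components is $Y_q^{\,r}$.
As $|Y_\bullet|$ is contractible, we get $\Bun\simeq|\cB^{Y_\bullet}|$.
The claim follows by totalization.
\end{proof}

\end{document}
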